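\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\lie[1]{\mathfrak{#1}}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\gm{\lie g^{\lie m}}
\newcommand\St{\mathrm{St}}
\newcommand\Sh{\mathrm{Sh}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\cP{\mathcal P}
\newcommand\cD{\mathcal D}
\newcommand\cK{\mathcal K}
\newcommand\cT{\mathcal T}
\newcommand\sP{\mathsf P}
\newcommand\bs{\bar\sigma}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{On the Broadhurst-Kreimer conjecture in depths four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the depth-graded motivic Lie algebra in depths at most $5$ and in all weights. It has the presentation predicted by the Broadhurst-Kreimer conjecture: a generator in depth $1$ for each odd weight $\ge3$, and a relation in depth $2$ and a generator in depth $4$ for each cuspidal eigenform of level one. This proves the conjecture for motivic multiple zeta values modulo $\zeta(2)$ in these depths. In depth $6$ we obtain the conjectured upper bound. We also show that in depth $4$ and even weight, every element of the linearized Lie algebras $\lie{ls}$ and $\lie{lkrv}$ comes from $\lie{grt}$.
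\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

This article is concerned with the depth filtration on the motivic Lie algebra $\gm$, the Grothendieck-Teichm\"uller Lie algebra $\lie{grt}$, the double shuffle Lie algebra $\lie{ds}$ and the Kashiwara-Vergne Lie algebra $\lie{krv}$. It is now known that $\gm$ is free \cite{Br1} and equal to $\lie{grt}$ \cite{OAI,W}. Its associated graded for the depth is not free, and describing it is the object of the Broadhurst-Kreimer conjecture \cite{BK}, in the motivic form due to Brown \cite{Br2,Br3}. The conjecture predicts that each cusp form for $\mathrm{SL}_2(\Z)$ intervenes exactly twice, as a relation in depth $2$ and as a generator in depth $4$.

In depths $\le3$ the conjecture is known by work of Zagier and Goncharov \cite{G1,G2}. Furusho, Komiyama, Raphael and Schneps \cite[Corollary 1.14]{FKRS} showed that in these depths the associated gradeds of $\lie{grt}$, $\lie{ds}$ and $\lie{krv}$ all agree with the linearized Lie algebras $\lie{ls}$ and $\lie{lkrv}$, and they expect such equalities in every depth. Depth $4$ is the first in which new generators should appear, and depth $5$ is the first in which they are bracketed with the old ones.

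We prove the conjecture in depths $4$ and $5$, and the conjectured upper bound in depth $6$ (Theorem \ref{main} and Corollary \ref{mzv}). We show that the element attached to a cusp form does not vanish in depth $4$, even modulo brackets (Theorem \ref{exc}), and we extend the comparison of \cite{FKRS} to depth $4$ in even weight (Corollary \ref{five}). We do not prove the conjecture in all depths: the lower bound in depth $6$, and both bounds beyond it, remain open.

The closest earlier work is Goncharov's. He introduced the modular complexes, which relate depth $r$ to the cohomology of $\GL_r(\Z)$, and he treated rank $4$ in \cite{G3}. Assuming a corrected form of Horozov's computation for $\GL_4(\Z)$ \cite{H}, he concluded that the double shuffle relations are complete in depth $4$ \cite[Theorem 5.7]{G3}. Our treatment of depth $4$ makes no such assumption, and it derives the non-vanishing of the new generators from that of an $L$-value. To our knowledge the results in depths $5$ and $6$ are new. For totally odd multiple zeta values, an upper bound in depth $4$ is due to Tasaka \cite{T}. Naef and Willwacher \cite{NW} verified the conjecture by computer in a large finite range.

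The proof has three parts. The first is a resolution of the Steinberg module of $\GL_r(\Z)$ for $r\le6$. It is an integral version of results known over fields \cite{MPW,CRR,KRS}, and we obtain it from a height filtration of the kind used in \cite{CP}. The second is a bound for the cohomology of $\GL_r(\Z)$ with symmetric power coefficients, which comes from weighted cohomology \cite{GHM,N}; see \cite{D} for the related vanishing problem with trivial coefficients. The third uses \'Ecalle's mould $pal$ to identify the depth $4$ elements with explicit cohomology classes.

\vskip .2cm
\noindent{\bf Structure of the article.}
The results are stated in \S\ref{s1}. In \S\ref{s2} we rewrite $\lie{ls}$ in terms of lattice polygons and relate it to Steinberg modules. The three parts of the proof occupy \S\ref{s3}, \S\ref{s4} and \S\ref{s5}, and they are combined in \S\ref{s6}. Appendix \ref{app} contains the proof of Lemma \ref{pres}.

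\section{Statements of main results}\label{s1}

\subsection{The Lie algebras and their linearized versions}
We use the language of moulds as in \cite[\S3]{FKRS}. A Lie polynomial in $x,y$ of weight $n$ and depth $r$ is identified with an alternal polynomial in $u_1,\dots,u_r$ of degree $n-r$. The Poisson bracket becomes the $ari$-bracket, which we write $\{\,,\}$. The space $\lie{ls}^r$ consists of the alternal polynomials with alternal swap, which for $r=1$ are required to be even. The space $\lie{lkrv}^r$ consists of the alternal push-invariant polynomials with circ-neutral swap. Both are taken in weights $\ge3$.

We write $gr^r_n$ for the part of depth $r$ and weight $n$ of the associated graded. By \cite{F,AT,FKRS} there are injections
\begin{equation}\label{chain}
\begin{gathered}
gr\,\gm\hookrightarrow gr\,\lie{grt}\hookrightarrow gr\,\lie{ds}\hookrightarrow\lie{ls}\hookrightarrow\lie{lkrv},\\
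gr\,\lie{grt}\hookrightarrow gr\,\lie{krv}\hookrightarrow\lie{lkrv}.
\end{gathered}
\end{equation}
We regard $\gm$ as a Lie subalgebra of $\lie{ds}$. It is generated by elements $\sigma_n$ of odd weight $n\ge3$ whose depth $1$ part is $\bs_n=u^{n-1}$. This is the only property of $\gm$ used in the proofs of our theorems.

\subsection{Period polynomials and the Broadhurst-Kreimer Lie algebra $\lie{bk}$}
Let $\sP_n$ be the space of homogeneous $f\in\Q[x,y]$ of degree $n-2$ which are even in each variable and satisfy
$$f(x,0)=0,\qquad f(x,y)=-f(y,x),\qquad f(x,y)+f(y,x+y)+f(x+y,x)=0.$$
Its dimension is the dimension $s_n$ of the space of cusp forms of weight $n$. Put
$$\mathbb O=\frac{s^3}{1-s^2},\qquad \mathbb S=\sum_n s_ns^n=\frac{s^{12}}{(1-s^4)(1-s^6)}.$$
Write $f=\sum\lambda_{ij}x^{i-1}y^{j-1}$. The quadratic relations between the $\bs_n$ are exactly the relations $\sum\lambda_{ij}\{\bs_i,\bs_j\}=0$ with $f\in\sP=\bigoplus\sP_n$ (Ihara-Takao; see \cite{G2,S1}). Since $\lie{ls}^3_n=0$ for even $n$, the element
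$$\hat c(f)=\tfrac12\sum\lambda_{ij}\{\sigma_i,\sigma_j\}\in\gm$$
has depth $\ge4$. Following \cite{Br3}, we let $c(f)\in gr^4\gm$ be its class.

\begin{defn}
Let $\lie{bk}$ be the bigraded Lie algebra generated by symbols $a_n$ of depth $1$ and odd weight $n\ge3$, and symbols $e_f$ of depth $4$ and weight $n$ depending linearly on $f\in\sP_n$, with the relations $\sum\lambda_{ij}[a_i,a_j]=0$ for $f\in\sP$. Let
$$\iota:\lie{bk}\to gr\,\gm,\qquad a_n\mapsto\bs_n,\quad e_f\mapsto c(f).$$
\end{defn}

The motivic Broadhurst-Kreimer conjecture asserts that $\iota$ is an isomorphism and that the enveloping algebra has the Hilbert series
\begin{equation}\label{BKseries}
\sum_{n,r}b_{n,r}s^nt^r=\frac1{1-\mathbb Ot+\mathbb St^2-\mathbb St^4}.
\end{equation}

\subsection{Results on the depth-graded Lie algebras}

\begin{thm}\label{main}
(i) The map $\iota$ is bijective in depths $r\le5$ and surjective in depth $6$.

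(ii) The Hilbert series of $U\lie{bk}$ agrees with \eqref{BKseries} modulo $t^7$.
\end{thm}

By \cite{OAI,W}, the same holds with $\lie{grt}$ in place of $\gm$. The depth-graded algebra of motivic multiple zeta values modulo $\zeta(2)$ is dual to $U(gr\,\gm)$ \cite{Br2}, and it surjects onto its real counterpart. We therefore have the following.

\begin{cor}\label{mzv}
Modulo $\zeta(2)$ and lower depth, the motivic multiple zeta values of weight $n$ and depth $r$ span a space of dimension exactly $b_{n,r}$ if $r\le5$, and at most $b_{n,6}$ if $r=6$. In depths $4$ and $5$ the generating series are
$$\mathbb O^4-3\mathbb O^2\mathbb S+\mathbb S^2+\mathbb S\qquad\text{and}\qquad
\mathbb O^5-4\mathbb O^3\mathbb S+3\mathbb O\mathbb S^2+2\mathbb O\mathbb S.$$
For real multiple zeta values, the dimension is at most $b_{n,r}$ for all $r\le6$.
\end{cor}

One step of the proof is the following description of the new generators.

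\begin{thm}\label{exc}
For every $n$, the map $f\mapsto c(f)$ is an isomorphism
$$\sP_n\overset\sim\to\lie{ls}^4_n/\{\lie{ls},\lie{ls}\}^4_n.$$
\end{thm}

\begin{cor}\label{five}
For all even $n$ we have
$$gr^4_n\gm\simeq gr^4_n\lie{grt}\simeq gr^4_n\lie{ds}\simeq gr^4_n\lie{krv}\simeq\lie{ls}^4_n\simeq\lie{lkrv}^4_n.$$
\end{cor}

\subsection{Results on Steinberg modules}
The rational Steinberg modules $\St(L)$ of lattices $L$ form an algebra under direct sum. Let $\cK$ be its quadratic dual Lie coalgebra. It receives a map from the Lie coalgebra $\cD$ of polygons modulo double shuffle relations, whose Chevalley-Eilenberg complex is Goncharov's modular complex. The definitions are in \S\ref{s2}.

\begin{thm}\label{stein}
Let $L$ be a lattice of rank $r$.

(i) If $r\le6$, the Chevalley-Eilenberg complex $\Lambda\cK(L)$ is a resolution of $\St(L)$.

(ii) The map $\cD(L)\to\cK(L)$ is surjective if $r\le5$ and bijective if $r\le4$.
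\end{thm}

For $r\le4$ this amounts to Goncharov's comparison of the modular and Voronoi complexes \cite{G1,G3}. The theorem is proven in \S\ref{s3}.

\section{Reformulation of $\lie{ls}$ in terms of polygons}\label{s2}

\subsection{Steinberg modules}
Let $L$ be a free abelian group of rank $r$. A \emph{summand} is a direct summand of $L$. A \emph{line} is a summand of rank $1$, and we often denote it by one of its generators. Put $V(L)=\mathrm{Sym}(L\otimes\Q)=\bigoplus V_k(L)$.

The complex $\Sh(L)$ is spanned over $\Q$ by alternating symbols $\Phi=[v_1,\dots,v_m]$ in lines, placed in degree $m-r$. A symbol is zero unless its lines span $L\otimes\Q$, and the differential is the alternating sum of omissions. This complex depends only on $L\otimes\Q$, and it is a projective resolution of $\St(L)$ over $\Q[\GL(L)]$ \cite{AGM}. We set
$$E^j(r,W)=\mathrm{Ext}^j_{\GL_r(\Z)}(\St(\Z^r),W).$$

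An equivariant cochain $x$ on $\Sh(\Z^r)$ defines a cochain $x_L$ for every lattice $L$ of rank $r$. Let $x$ and $y$ be cocycles in ranks $a$ and $r-a$ whose values can be multiplied, for instance with $x$ valued in $V$ and $y$ in $\Q$. Following \cite{AMP}, put
\begin{equation}\label{star}
(x*y)(\Phi)=\sum_M\pm\,x_M(\Phi\cap M)\,y_{L/M}(\Phi\smallsetminus M).
\end{equation}
Here $M$ runs over the summands of rank $a$, and the sign is that of the shuffle. Omitting a line commutes with splitting $\Phi$ along $M$, so $x*y$ is a cocycle.

We work in the category of families $X=(X(M))$ of vector spaces indexed by the summands of $L$, with the tensor product
$$(X\otimes Y)(M)=\bigoplus_{M=M'\oplus M''}X(M')\otimes Y(M'').$$
The decompositions are taken over $\Z$. This is a semisimple $\Q$-linear symmetric monoidal category, so the Poincar\'e-Birkhoff-Witt theorem (PBW) and Koszul duality apply in it. Duals are complete vector spaces: infinite sums are allowed in them, and subspaces are taken closed. Concatenation makes $\Sh$ and $\St$ graded-commutative algebras.

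\subsection{Polygons}
The constructions of this paragraph are Goncharov's \cite{G1,G2,G3}.

\begin{defn}
A \emph{polygon} spanning a summand $M$ is a cyclic sequence $\pi=(z_0,\dots,z_m)$ in $L$, up to translation and up to $z\mapsto-z$, such that the $u_i=z_i-z_{i-1}$ ($1\le i\le m$) form a basis of $M$. These vectors and $u_0=z_0-z_m$ are its \emph{edges}. The lines $z_i-z_j$, edges included, are its \emph{chords}.

Let $\cP(M)$ be the span of these polygons modulo the \emph{edge shuffles}, which are the sums over all shuffles of $(u_1,\dots,u_i)$ with $(u_{i+1},\dots,u_m)$, for $0<i<m$. Let $\cD(M)$ be the quotient of $\cP(M)$ by the \emph{vertex shuffles}, in which $z_0$ is fixed and $(z_1,\dots,z_i)$ is shuffled with $(z_{i+1},\dots,z_m)$.
\end{defn}

Both $\cP$ and $\cD$ are Lie coalgebras under
$$\delta\pi=\sum(z_{j+1},\dots,z_i)\wedge(z_i,\dots,z_j),$$
where the sum is over the vertices $z_i$ and the edges $z_jz_{j+1}$ not containing $z_i$.

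A mould $A$ defines the equivariant function $\pi\mapsto A(u_1,\dots,u_r)$, which we also write $A(u_0,\dots,u_r)$. Invariance under rotation is push-invariance, and the two kinds of shuffles express the alternality of $A$ and of $swap(A)$. Elements of $\lie{ls}$ are push-invariant and of even degree \cite[Lemma 2.5.5]{S2}. Hence
\begin{equation}\label{lsD}
\bigoplus_r\Hom_{\GL_r(\Z)}\bigl(\cD(\Z^r),V\bigr)=\Q\bs_1\oplus\lie{ls},\qquad\bs_1=1.
\end{equation}
On push-invariant moulds, the terms of the $ari$-bracket are those of the transpose of $\delta$. In particular, for even $\sigma$ of depth $1$,
\begin{equation}\label{br}
\{\sigma,A\}(u_0,\dots,u_r)=\sum_{i\bmod r+1}\bigl(\sigma(u_{i+1})-\sigma(u_i)\bigr)A(\dots,u_i+u_{i+1},\dots).
\end{equation}
Thus $\bs_1$ is central.

A triangulation of $\pi$ gives a symbol in $\Sh(M)$: list $u_0$ first, and then, for each triangle, its two sides facing away from $u_0$ in their natural order. Let $[\pi]$ be the sum over all triangulations. It is invariant under rotation. Exchanging the two sides of one triangle changes the sign, so edge shuffles go to $0$. In $d[\pi]$ the omitted diagonals cancel in pairs, and the omitted edges give $\pm\delta\pi$. We obtain a chain map
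\begin{equation}\label{tree}
\Lambda\cP\hookrightarrow\Sh.
\end{equation}
To see that it is injective, fix the set of edges. Modulo edge shuffles it suffices to consider the polygons in which $u_0$ is followed by $u_1$, and each of these is the only one that contains its own triangulation by diagonals from $z_0$.

\subsection{The quadratic dual of the Steinberg algebra}
Let $\lie t$ be the Lie algebra with one generator $t_\ell$ for each line $\ell$, and the relations
\begin{equation}\label{rel}
\Bigl[t_v,\sum_{\ell\,:\,v\oplus\ell=\Pi}t_\ell\Bigr]=0
\end{equation}
for every line $v$ in a summand $\Pi$ of rank $2$. Let $\cK$ be the Lie coalgebra dual to $\lie t$. Since $\St(\Pi)$ is the space of divisors of degree $0$ on the lines of $\Pi$, this is the quadratic dual of $\St$. The cobracket of a triangle vanishes in $\St(\Pi)$, so iterating $\delta$ gives a map of Lie coalgebras $\cD\to\cK$. In ranks $\ge2$, an element of $\cK$ with zero cobracket is zero.

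For a set $B$ of lines, let $\St_B\subset\St$ be spanned by the symbols with all lines in $B$. Let $\lie t_B$ be the quotient of $\lie t$ by the $t_\ell$ with $\ell\notin B$. Its dual $\cK_B\subset\cK$ consists of the elements \emph{supported on $B$}, and it contains every polygon whose chords lie in $B$.

We call $B$ \emph{Koszul} if $\Lambda\cK_B(M)$ is a resolution of $\St_B(M)$ for every summand $M$. Equivalently, the Harrison homology of $\St_B$ in degree $M$ is concentrated in tensor length $\mathrm{rank}\,M$, where it equals $\cK_B(M)$.

\subsection{Heights}\label{heights}
Let $h:L\to\Z$ be linear. Let $B_{\le N}$ and $B_{<N}$ be the sets of lines with $|h|\le N$ and $|h|<N$, and abbreviate the subscripts accordingly. The \emph{width} of a polygon is $\max h(z_i)-\min h(z_i)$.

For $N\ge1$ put $J=\ker(\lie t_{\le N}\to\lie t_{<N})$. Let $F$ be the free Lie algebra on letters $y_p$, for $p$ primitive with $0<h(p)\le N$. Its dual is spanned by words $(p_1,\dots,p_m)$ modulo shuffles. Send such a word to the class of the polygon $(0,p_1,\dots,p_m)$ in $\cK_{\le N}/\cK_{<N}$. A term of $\delta$ which cuts at a vertex other than $0$ has a factor of width $<N$. So, up to the sign convention for $\delta$, this is a map of Lie coalgebras, and its transpose is a Lie algebra homomorphism
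$$\rho:J\to F.$$

\begin{lem}[cf. \cite{CRR,KRS} over a field]\label{one}
Let $\varphi:L\to\Z$ be surjective, and let $B$ be a set of lines on which $|\varphi|\le1$. Every element of $\cK_B(L)$ is a combination of polygons $(0,p_1,\dots,p_r)$ with $\varphi(p_i)=1$ and $p_i\in B$. The only relations in $\cK(L)$ between polygons of this form are the shuffles of the $p_i$.
\end{lem}

\begin{proof}
Take $h=\varphi$ and $N=1$, so that $J(L)=\lie t_{\le1}(L)$. For $\varphi(p)=1$ and $\varphi(w)=0$, relation \eqref{rel} reads $[t_p,t_w]=-[t_p,t_{p+w}+t_{p-w}]$. So the $t_p$ generate $J$ as a Lie algebra. As $\rho(t_p)=y_p$, the map $\rho$ is an isomorphism with inverse $y_p\mapsto t_p$. The lemma is the dual statement.
\end{proof}

In rank $3$, we call the symbol formed by the six chords of a polygon a \emph{tetrahedron}.

\begin{lem}\label{pres}
(i) The boundary of a tetrahedron is, up to sign, the image under \eqref{tree} of the vertex shuffle on its four vertices.

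(ii) The map $\cD(L)\to\cK(L)$ is injective for $r\le4$.
\end{lem}

The proof is given in Appendix \ref{app}.

\section{The resolution of the Steinberg module (Theorem \ref{stein})}\label{s3}

\subsection{Adding one line}
Let $B$ be a set of lines and let $v\notin B$. Put $\bar L=L/v$, and let $\bar B$ be the set of lines spanned by the images of $B$. For a family $X$ on $L$, define a family on $\bar L$ by $\tilde X(\bar M)=\bigoplus X(M)$, where $M$ runs over the summands that project isomorphically onto $\bar M$. The functor $X\mapsto\tilde X$ is exact and monoidal.

Let $\lie a$ be the dual of $\tilde\cK_B$, and let $\lie n=\lie t_{\bar B}$. The projection $\tilde\cK_B\to\cK_{\bar B}$ is dual to the map $\lie n\to\lie a$ which sends $t_{\bar w}$ to the sum of the $t_w$ over the lifts $w\in B$ of $\bar w$.

\begin{lem}\label{add}
Assume that $B$ and $\bar B$ are Koszul and that $\tilde\cK_B\to\cK_{\bar B}$ is surjective. Put $\cT=(U\lie a/U\lie a\cdot\lie n)^*$. Then $B\cup\{v\}$ is Koszul, and for $M\supset v$ the map $\xi\mapsto(u\mapsto\langle\xi,u\cdot t_v\rangle)$ is an isomorphism
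$$\cK_{B\cup\{v\}}(M)/\cK_B(M)\overset\sim\to\cT(M/v).$$
Moreover, $\cT$ is a commutative algebra whose space of indecomposables is
$$\mathcal R=\ker(\tilde\cK_B\to\cK_{\bar B}).$$
\end{lem}

\begin{proof}
The space $\St_B(M)$ is the top degree part of the Orlik-Solomon algebra of the lines of $B$ in $M$. Deletion and restriction \cite[Ch.~3]{OT} therefore give, for $M\supset v$, an exact sequence
$$0\to\St_B(M)\to\St_{B\cup\{v\}}(M)\to\St_{\bar B}(M/v)\to0.$$
In a decomposition of $M$, at most one factor contains $v$. Modulo shuffles we may put that factor first. So the quotient of the Harrison complexes of $\St_{B\cup\{v\}}$ and $\St_B$ is the one-sided bar complex computing $\mathrm{Tor}^A(\St_{\bar B},\Q)$, where $A=\widetilde{\St}_B$.

The algebras $A$ and $\St_{\bar B}$ are Koszul, with duals $\lie a$ and $\lie n$. Hence this Tor is the homology of the Koszul complex $\St_{\bar B}\otimes(U\lie a)^*$, which is $H^*(\lie n,(U\lie a)^*)$. By assumption $\lie n$ is a subalgebra of $\lie a$, so $U\lie a$ is free over $U\lie n$ and only $H^0=\cT$ survives. It lies in maximal tensor length. The long exact sequence of Harrison homology gives the first two assertions. The last one holds because, by PBW, the cocommutative coalgebra $U\lie a/U\lie a\cdot\lie n$ has primitive part $\lie a/\lie n$.
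\end{proof}

\subsection{Koszul sets of lines}
Consider the following statements, for all lattices $L$ of rank $r$ and all $h$.

\vspace{.1cm}
$(a_r)$ Every $B$ with $B_{<N}\subset B\subset B_{\le N}$, $N\ge1$, is Koszul.

$(b_r)$ $\cK(L)$ is spanned by polygons.

$(c_r)$ For $N\ge0$, $\cK_{\le N}(L)$ is spanned by polygons of width $\le N$.
\vspace{.1cm}

\noindent They are clear for $r=1$. The case $h=0$, which concerns the set of all lines, follows from any non-zero $h$ by letting $N\to\infty$. We therefore assume $h\neq0$ in the proofs.

\begin{lem}\label{slab}
If $(a)$ and $(b)$ hold in ranks $<r$, then $(a_r)$ holds, and Lemma \ref{add} applies to $B_{<N}$ and any line $v$ with $h(v)=N\geq1$.
\end{lem}

\begin{proof}
The set $B_{\le0}$ lies in $\ker h$, so it is Koszul. Add the other lines one at a time, following a well-ordering which refines $|h|$. Koszulness passes to increasing unions. When we add $v$ with $h(v)=N$, each element of $\bar L$ has a lift with $0\le h<N$. So $\bar B$ is the set of all lines of $\bar L$, and lifting the vertices in this way shows that every polygon of $\bar L$ has a lift of width $<N$. By $(b)$, Lemma \ref{add} applies.
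\end{proof}

\begin{lem}\label{two}
Assume $(a)$ and $(c)$ in ranks $<r$. Let $v$ be a line with $h(v)=N\ge1$, and let $\varphi:L\to\Z$ be surjective with $\varphi(v)=0$. Then Lemma \ref{add} applies to $v$ and
$$B^\varphi=B_{<N}\cap\{|\varphi|\le1\}.$$
\end{lem}

\begin{proof}
The image of $B^\varphi$ in $L/v$ is $\{|\varphi|\le1\}$. This set is Koszul, and its Lie coalgebra is spanned by polygons with chords in it. These lift to $B^\varphi$ as above. It remains to show that $B^\varphi$ is Koszul.

Start from the Koszul set $B_{<N}\cap\ker\varphi$, and add the vectors $p$ with $\varphi(p)=1$ and $|h(p)|<N$ in order of decreasing $h(p)$. Consider the step at which $p$ is added, put $j=h(p)$, and identify $L/p$ with $\ker\varphi$. The image of the lines already present is $B_{<N'}\cap\ker\varphi$, where $N'=\max(N,N-j)$. By $(c)$, it suffices to lift each polygon of width $<N'$ in $\ker\varphi$.

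Translate the polygon so that its least height is $0$, and add $p$ to each vertex of height $\ge N$. The moved vertices have width $<N$, and so do the others. A chord from an unmoved vertex to a moved one has $\varphi=1$ and $j<h<N$, so it is already present. Thus Lemma \ref{add} applies at each step.
\end{proof}

\subsection{Generation by polygons}

\begin{prop}\label{gen}
The statement $(b_r)$ holds for $r\le5$, and $(c_r)$ holds for $r\le4$.
\end{prop}

\begin{proof}
Let $2\le r\le5$. By induction and Lemma \ref{slab}, we may assume $(a)$ in ranks $\le r$ and $(c)$ in ranks $<r$. Since $\cK_{\le0}(L)=0$, it suffices to study $\cK_{\le N}(L)$ modulo $\cK_{<N}(L)$ for $N\ge1$. In Steps 2 and 3, we fix a line $v$ with $h(v)=N$, and $\cT$ and $\mathcal R$ refer to $B_{<N}$ and $v$.

\vspace{.2cm}
\noindent{\bf Step 1.} \emph{Modulo $\cK_{<N}(L)$, the space $\cK_{\le N}(L)$ is spanned by polygons of width $\le N$ and by the spaces $\cK_{B_{<N}\cup\{v\}}(L)$ with $h(v)=N$.}

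Take a polygon of width $N$. Apply Lemma \ref{one} with $\varphi$ equal to $0$ on its lowest vertices and $1$ on the others. This writes it as a combination of polygons $(0,p_1,\dots,p_m)$ with $0<h(p_i)\le N$. By $(c)$, it follows that $\rho:J\to F$ is injective in ranks $<r$.

Now $\rho(J)$ is a subalgebra of a free Lie algebra, so $H_2(\rho(J))=0$ by PBW. The space $[J,J](L)$ is a quotient of $(\Lambda^2J/d\Lambda^3J)(L)$. This involves only ranks $<r$, so it equals the corresponding space for $\rho(J)$, which injects into $\rho(J)$. Hence $\rho$ is injective on $[J,J](L)$.

Let $\gamma\in J(L)$ annihilate all the elements listed. Modulo $[J,J]$ we can write $\gamma=\sum_vu_v\cdot t_v$, where $h(v)=N$ and $u_v$ is a sum of words in the $t_\ell$, $\ell\in B_{<N}$. By Lemma \ref{add}, $u_v\in U\lie a\cdot\lie n$. By \eqref{rel}, the generators of $\lie n$ send $t_v$ into $[J,J]$. So $\gamma\in[J,J]$. Since $\gamma$ annihilates the polygons of width $\le N$, we have $\rho(\gamma)=0$, and so $\gamma=0$.

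\vspace{.2cm}
\noindent{\bf Step 2.} \emph{Proof of $(b_r)$.}

For $\varphi$ as in Lemma \ref{two}, let $\cT^\varphi\subset\cT$ and $\mathcal R^\varphi\subset\mathcal R$ be the objects attached to $B^\varphi$ and $v$. We claim that for each non-zero summand $\bar M\subset\bar L$,
\begin{equation}\label{claim}
\cT(\bar M)=\sum_{\varphi(\bar M)=\Z}\cT^\varphi(\bar M).
\end{equation}
The space $\cT^\varphi(\bar M)$ depends only on $\varphi|_{\bar M}$, and it equals $\cT(\bar M)$ if $\varphi|_{\bar M}=0$. A product $\cT(\bar M')\cT(\bar M'')$ is therefore handled by induction, taking $\varphi$ from $\bar M'$ and extending it by zero on $\bar M''$.

It remains to treat the indecomposables. As $\bar M$ has rank $\le4$, statement $(c)$ and Lemma \ref{pres}(ii) show that $\mathcal R(\bar M)$ is spanned by two kinds of elements:

\vspace{.1cm}
(A) differences of two lifts of width $<N$ of one polygon;

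(B) sums of lifts of width $<N$ of the terms of an edge shuffle, one lift being chosen for each term.
\vspace{.1cm}

\noindent Vertex shuffles contribute nothing further, since their terms have a common lift. In both cases only one set of edges $u_0,\dots,u_m$ occurs. Choose $\varphi$ with $\varphi(u_1)=1$, $\varphi(u_0)=-1$ and $\varphi(u_i)=0$ otherwise. Every chord is a sum of distinct edges, so the element lies in $\mathcal R^\varphi$. This proves \eqref{claim}.

By Lemma \ref{add}, we conclude that
\begin{equation}\label{sumphi}
\cK_{B_{<N}\cup\{v\}}(L)=\cK_{<N}(L)+\sum_\varphi\cK_{B^\varphi\cup\{v\}}(L).
\end{equation}
By Lemma \ref{one}, the last summands consist of combinations of polygons. Together with Step 1, this gives $(b_r)$.

\vspace{.2cm}
\noindent{\bf Step 3.} \emph{Proof of $(c_r)$ for $r\le4$.}

If $h(L)\subset\frac N2\Z$, the polygons just obtained from \eqref{sumphi} have vertices of heights $0,\pm N/2$, and we are done. Suppose that $h(L)\not\subset\frac N2\Z$. We show that $\cT$ is spanned by the polygons $(0,w_1,\dots,w_m,v)$ with $0<h(w_i)<N$.

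Put $w_0=0$ and $w_{m+1}=v$. On such polygons, the transpose of the action of the generators of $\lie a$ is, up to sign,
$$w_1\cdots w_m\mapsto\sum_i\bigl([w_i-w_{i-1}]-[w_{i+1}-w_i]\bigr)\otimes w_1\cdots\widehat{w_i}\cdots w_m.$$
By telescoping, this is a derivation of the shuffle product of words. So these polygons span a subalgebra of $\cT$. The class of $(0,w_1,\dots,w_m,v)$ in $\mathcal R$ is, up to sign,
\begin{equation}\label{move}
(0,w_1,\dots,w_m)-(v,w_1,\dots,w_m).
\end{equation}
It suffices to show that these classes span $\mathcal R$.

The lifts of width $<N$ of a polygon correspond to the ways of cutting the circle $\R/N\Z$ between the heights of its vertices. Consecutive lifts differ by adding $v$ to all the lowest vertices. Expand the first lift as in Step 1, and transport the expansion to the second. Their difference is then a combination of elements \eqref{move}. This deals with (A).

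For (B), it now suffices to find lifts of the edges, with sum zero, such that all partial sums have $|h|<N$: the lifted shuffle then vanishes. In rank $2$ any lift of width $<N$ will do. In rank $3$, let $\alpha_0,\dots,\alpha_3\in[0,N)$ be the heights of the edges modulo $N$. Suppose that $\mu$ of them are non-zero and that their sum is $qN$.
\begin{itemize}
\item If $q=0$, take all heights equal to $0$.
\item If $q=1$, subtract $N$ from one non-zero $\alpha_i$. The case $q=\mu-1$ follows by changing the signs of the edges.
\item Otherwise $\mu=4$ and $q=2$. If some $\alpha_i+\alpha_j>N$, subtract $N$ from both.
\end{itemize}
In each case the positive heights add up to less than $N$. The only case left is $\alpha_0=\dots=\alpha_3=N/2$. Then $\bar M=\bar L$ and $h(L)\subset\frac N2\Z$, which we have excluded.
\end{proof}

\noindent{\bf Proof of Theorem \ref{stein}.}
Proposition \ref{gen} and Lemma \ref{slab} give $(a_r)$ for $r\le6$, and hence (i). Part (ii) follows from Proposition \ref{gen} and Lemma \ref{pres}. \qed

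\section{The cohomology of $\GL_r(\Z)$ with symmetric power coefficients}\label{s4}

\subsection{An upper bound}
Let $X_r=\GL_r(\Z)\backslash\GL_r(\R)/\R^\times\mathrm O(r)$, regarded as an orbifold. By \cite{BS},
\begin{equation}\label{Hc}
E^j(r,W)=H_c^{j+r-1}(X_r,W).
\end{equation}
The reductive Borel-Serre compactification $\hat X_r$ has a stratum $X_{r_1}\times\dots\times X_{r_m}$ for each composition of $r$.

Let $W$ be irreducible of highest weight $(\lambda_i)$, and put $\Sigma=\{\lambda_i+r-i\}$. By Kostant's theorem, the constituents of the cohomology of the corresponding nilradical with coefficients in $W$ are indexed by the ordered partitions $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_m$ with $|\Sigma_i|=r_i$. List each block in decreasing order. The degree of the constituent is the number of pairs in which a smaller entry precedes a larger one. Its highest weight is the list minus $(r-1,\dots,0)$.

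Suppose that no proper non-empty subset of $\Sigma$ has the same mean as $\Sigma$. Then the two middle weighted complexes on $\hat X_r$ agree, and we denote them by $\mathcal W(W)$. We use two known facts.

\vspace{.1cm}
\noindent$\bullet$ (Goresky-Harder-MacPherson \cite{GHM}.) The complex $\mathcal W(W)$ restricts to $W$ on $X_r$. On a boundary stratum, its cohomology consists of the constituents for which every union $\Sigma_1\cup\dots\cup\Sigma_i$, $i<m$, has larger mean than $\Sigma$. On the closure of that stratum it is a sum of shifted weighted complexes of these constituents, with the inherited truncation.

\vspace{.1cm}
\noindent$\bullet$ (Nair \cite{N}, Borel-Casselman \cite{BC}.) The hypercohomology of $\mathcal W(W)$ vanishes unless $W$ is self-dual as a representation of $\mathrm{SL}_r$, that is, unless $\Sigma$ is symmetric about its mean. Indeed, by \cite{N} the isomorphism between the two middle weighted cohomologies factors through the $L^2$-cohomology, which vanishes for coefficients that are not self-dual.

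\begin{prop}\label{bound}
Let $r\ge3$, and let $k\ge\binom{r-1}2$ be even. Then
$$\dim E^j(r,V_k)\le\dim E^j(r-1,\Q)+\sum_{i\ \mathrm{even}}s_{k+i+2}\dim E^{j-i}(r-2,\Lambda^i\Q^{r-2}).$$
\end{prop}

\begin{proof}
Here $\Sigma=\{o,r-2,\dots,0\}$ with $o=k+r-1$. Let $I\subset\Sigma$ contain $o$ and at least one other element. The bound on $k$ implies that all elements of $I$ other than $o$ lie strictly below the mean of $I$. This has two consequences. First, the middle truncation for $I$ keeps exactly the partitions with $o$ in the first block. Second, $I$ is not symmetric if $|I|\ge3$.

In particular $\mathcal W(V_k)$ has no hypercohomology. By \eqref{Hc},
$$E^j(r,V_k)=H^{j+r-2}\bigl(\hat X_r\smallsetminus X_r,\mathcal W(V_k)\bigr).$$
Divide the boundary according to the size $r-a$ of the last block. The pieces are the locally closed sets $\hat X_a\times X_{r-a}$, $1\le a<r$. On such a piece, $\mathcal W(V_k)$ is a sum over the subsets $I\ni o$ of size $a$. By the first consequence, the term for $I$ is the shifted exterior product of the middle weighted complex of $I$ on $\hat X_a$ and a local system on $X_{r-a}$. By the second, its compactly supported cohomology vanishes for $a\ge3$.

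For $a=1$ we get $H_c^{j+r-2}(X_{r-1},\Q)=E^j(r-1,\Q)$. For $a=2$ and $I=\{o,r-2-i\}$, the constituent has degree $i$ and highest weight $(k,-i\,|\,1^i,0^{r-2-i})$. The first factor contributes the parabolic $H^1$ of $\GL_2(\Z)$ with coefficients in $V_{k+i}\otimes\det^{-i}$. This has dimension $s_{k+i+2}$ for even $i$, and it vanishes for odd $i$. The second factor contributes $H_c^{j-i+r-3}(X_{r-2},\Lambda^i)=E^{j-i}(r-2,\Lambda^i)$.
\end{proof}

\subsection{The homology of the Lie algebra $\lie k$}
Put
$$\lie k=\bigoplus_{r,k}\Hom_{\GL_r(\Z)}\bigl(\cK(\Z^r),V_k\bigr).$$
This Lie algebra is graded by the depth $r$ and the degree $k$, which is always even. Let $\lie k_+$ be its part of positive degree. By Theorem \ref{stein}(ii) and \eqref{lsD}, in depths $\le5$ we have $\lie k=\Q\bs_1\times\lie k_+$ and $\lie k_+\subset\lie{ls}$. In depths $\le4$ we have $\lie k_+=\lie{ls}$. We write $H_q(\lie k)_{r,k}$ for the bigraded parts of the homology.

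\begin{prop}\label{hom}
Let $k>0$ be even, with $k\ge\binom{r-1}2$.

(i) For $r=2$, $H_1(\lie k)_{r,k}=0$.

(ii) For $r=3$, $H_1(\lie k)_{r,k}=H_2(\lie k)_{r,k}=0$ and $\dim H_3(\lie k)_{r,k}\le s_{k+2}$.

(iii) For $r=4,5,6$ and $q\ge r-3$, $H_q(\lie k)_{r,k}=0$, except that
$$\dim H_1(\lie k)_{4,k}\le s_{k+4},\qquad\dim H_2(\lie k)_{5,k}\le s_{k+4}.$$
\end{prop}

\begin{proof}
Applying $\Hom_{\GL_r(\Z)}(-,V)$ to the resolution $\Lambda\cK(\Z^r)$ gives the depth $r$ part of the Chevalley-Eilenberg complex of $\lie k$. The term of degree $0$ of the resolution is spanned by products of lines, and the term of degree $1$ by products of a triangle and lines. Both are induced from finite groups, hence projective. The hyper-Ext spectral sequence therefore gives injections
\begin{equation}\label{edge}
H_{r-j}(\lie k)_{r,k}\hookrightarrow E^j(r,V_k)\qquad(j\le3).
\end{equation}
Now (i) follows from $H^2_c(X_2,V_k)=0$. Part (ii) follows from Proposition \ref{bound} and $H^*_c(X_2,\Q)=0$.

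Let $r\ge4$ and $j\le3$. Write $L=L_1\oplus L_2$ with $L_1$ of rank $a\in\{1,2\}$. Let $res_a$ be restriction along $\St(L_1)\otimes\St(L_2)\to\St(L)$, followed by the projection $V(L)\to V(L_1)$. The degree $0$ part of $\Lambda\lie k$ vanishes in depths $2$ to $5$, so $res_a$ kills the image of \eqref{edge}.

Consider the classes $\bs_{k+1}*y$ with $y\in E^j(r-1,\Q)$, and $f*y'$ with $f\in\sP_{k+2}\subset E^0(2,V_k)$ and $y'\in E^j(r-2,\Q)$. Since $\bs_{k+1}(0)=0$ and $f(x,0)=0$, only the terms of \eqref{star} with $M\subset L_1$ survive restriction. Thus
$$res_1(\bs_{k+1}*y)=\bs_{k+1}\otimes y,\qquad res_1(f*y')=0,\qquad res_2(f*y')=f\otimes y'.$$
These classes therefore span a space of dimension $\dim E^j(r-1,\Q)+s_{k+2}\dim E^j(r-2,\Q)$ which meets the image of \eqref{edge} trivially. Proposition \ref{bound} leaves
$$\dim H_{r-j}(\lie k)_{r,k}\le s_{k+4}\dim E^{j-2}(r-2,\Lambda^2).$$

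We bound the last factor using $\Lambda\cK(\Z^m)$ with $m=r-2$. Changing the sign of a basis vector fixes a product of lines, so there are no equivariant $0$-cochains with values in $\Lambda^2$. For the same reason, the value of a $1$-cochain on a product of a triangle and lines lies in the exterior square of the plane of the triangle. Hence $\dim E^1(m,\Lambda^2)\le1$. For $m=4$, exchanging the two lines shows that this value is $0$.
\end{proof}

\section{The elements $c(f)$ (Theorem \ref{exc})}\label{s5}

\begin{prop}\label{nonzero}
If $f\in\sP_n$ and $c(f)\in\{\lie{ls},\lie{ls}\}$, then $f=0$.
\end{prop}

We may assume that $n\ge12$ is even, and we put $k=n-4$. The proof has four steps. We express $c(f)$ through moulds with poles, compare it with a product of the form \eqref{star}, evaluate that product by means of Hecke operators, and conclude from the non-vanishing of an $L$-value.

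\subsection{Step 1: A polar formula for $c(f)$}
The operator $Ad_{ari}(invpal)=\exp(-ad_{ari}(lopal))$ is a Lie algebra homomorphism which preserves lowest-depth terms. It sends $\lie{ds}$ to moulds which are alternal and push-invariant, have alternal swap up to a constant, and have denominator dividing $u_0u_1\cdots u_r$. This is due to \'Ecalle \cite{Ec} and Baumard; see \cite[Theorem 4.6.1]{S2}, \cite[Theorem 4.35]{B} and \cite[\S4.3]{FKRS}. The first components of $lopal$ are
$$l_1=-\frac1{2u_1},\qquad l_2=\frac{u_1-u_2}{12u_1u_2(u_1+u_2)}.$$
By parity, the image of $\sigma_j$ has no component of depth $2$. Write it as $\bs_j+\tau_j+\cdots$, with $\tau_j$ of depth $3$. As in \cite{Br3}, we get
\begin{equation}\label{cf}
c(f)=\sum\lambda_{ij}\{\bs_i,\tau_j\}.
\end{equation}
Each $\tau_j$ is a function on $\cP$. It is homogeneous of degree $j-3$, so for $j\ne3$ it also vanishes on vertex shuffles.

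We compute its poles. Write $\sigma=\bs_j$, and for $u_1+u_2+u_3=0$ put
$$D_1=\frac{\sigma(u_2)-\sigma(u_3)}{u_1},\quad D_2=\frac{\sigma(u_3)-\sigma(u_1)}{u_2},\quad D_3=\frac{\sigma(u_1)-\sigma(u_2)}{u_3}.$$
The depth $2$ component of $\sigma_j$ must be $\psi=\{l_1,\sigma\}=\frac12(D_3-D_1-D_2)$. Modulo polynomials, $\tau_j\equiv-\frac12\{l_1,\psi\}-\{l_2,\sigma\}$. Along $u_1+u_2+u_3=0$, the residue of $\{l_1,\psi\}$ is
$$-\tfrac12\bigl(\psi(u_1,u_2)-\psi(u_2,u_3)\bigr)=\tfrac12(D_1-D_3),$$
and that of $\{l_2,\sigma\}$ is $-\frac16(D_1-D_3)$. Since $u_0=-u_1-u_2-u_3$,
\begin{equation}\label{pole}
\text{the polar part of $12\tau_j$ along $u_0=0$ is }(D_1-D_3)/u_0.
\end{equation}
The other polar parts follow by rotation. For $j=3$, the polar parts and alternality determine the mould, and we find
\begin{equation}\label{tau3}
12\tau_3=-4-3\sum_{i\bmod4}\frac{u_{i+2}}{u_i}.
\end{equation}
In the vertex shuffle of three quadrilaterals, each pair of opposite edges occurs twice, with opposite relative orientations. So $12\tau_3$ takes the value $-12$ on it.

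\subsection{Step 2: The cohomology class of $c(f)$}
Put $V^+(L)=\sum_\ell\ell^{-1}V(L)$ inside the field of fractions of $V(L)$. Then $V^+/V=\bigoplus_\ell\ell^{-1}V(L/\ell)$. Repeating the construction in each $L/\ell$ gives an exact sequence
\begin{equation}\label{four}
0\to V\to V^+\to V^{++}\to V^\circ\to0,
\end{equation}
where
$$V^{++}=\bigoplus_\ell\ell^{-1}V^+(L/\ell),\qquad V^\circ=\bigoplus_{\ell\subset\Pi}\ell^{-1}(\Pi/\ell)^{-1}V(L/\Pi),$$
and $\Pi$ runs over the summands of rank $2$. Let $\partial:E^1(r,V^\circ)\to E^3(r,V)$ be the composite of the two connecting maps.

Define a $V^{++}$-valued function on $\cP$ in rank $2$ by
$$\theta(u_0,u_1,u_2)=\sum_{i\bmod3}u_i^{-1}u_{i+1}^{-1},$$
where the $i$-th term lies in the summand $\ell=u_i$. By \eqref{br}, the component of $\{\theta,\bs_j\}$ at the edge $u_0$ is $(D_1-D_3)/u_0$. Its component at the diagonal $u_i+u_{i+1}$ vanishes, because $\bs_j$ is even. So \eqref{pole} says that
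\begin{equation}\label{theta}
\{\theta,\bs_j\}\text{ is the image of $12\tau_j$ under $V^+\to V^{++}$.}
\end{equation}
In rank $2$, $\Lambda\cP$ is a retract of $\Sh$. So the image of $\theta$ in $V^\circ$ extends to a $1$-cocycle $\bar\theta$ on $\Sh$. Formula \eqref{star} then defines $V^\circ$-valued cocycles $\bar\theta*\bs_3$ in rank $3$ and $\bar\theta*f$ in rank $4$. Put
$$z=\partial(\bar\theta*\bs_3)\in E^3(3,\Q).$$

\begin{lem}\label{class}
We have $z\ne0$. If $c(f)\in\{\lie{ls},\lie{ls}\}$, then $\partial(\bar\theta*f)$ is a multiple of $\bs_{k+1}*z$.
\end{lem}

\begin{proof}
Let $Y\subset\Sh(L)$ be obtained from $\Lambda\cP(L)$ by adding the tetrahedra if $r=3$, and the products of a line and a tetrahedron if $r=4$. Its terms are induced from finite groups. By Lemma \ref{pres}(i) and Theorem \ref{stein}, $H_0(Y)=\St(L)$ and $H_1(Y)=H_2(Y)=0$. So a class in $E^j$, $j\le3$, is determined by its restriction to $Y$, and $\partial$ can be computed on $Y$.

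For $r=3$, the cocycle $\bar\theta*\bs_3$ lifts on $Y$ to $\theta\wedge\bs_3$. By \eqref{theta}, the coboundary of this lifts to $\pm12\tau_3$. Hence $z$ is represented on $Y$ by $\pm12\tau_3\circ d$, which is non-zero on tetrahedra by \eqref{tau3}. It is not a coboundary, since there are no non-zero constant alternal moulds in depth $3$.

For $r=4$, the cocycle $\bar\theta*f$ lifts on $Y$ to $\theta\wedge\frac12\sum\lambda_{ij}\bs_i\wedge\bs_j$. Since $\sum\lambda_{ij}\{\bs_i,\bs_j\}=0$, its coboundary lifts to $\pm12\sum\lambda_{ij}\bs_i\wedge\tau_j$. The coboundary of the latter represents $\partial(\bar\theta*f)$. On $\cP(L)$ it equals $\pm12c(f)$, by \eqref{cf}. On the product of a line and a tetrahedron only $j=3$ contributes, and we get a multiple of $\bs_{k+1}\otimes z$.

On the other hand, contracting a line which lies in a triangle produces a repeated line. So $\bs_{k+1}*z$ vanishes on $\cP(L)$, and it equals $\bs_{k+1}\otimes z$ on the product of a line and a tetrahedron. Finally, if $c(f)$ is a sum of brackets of elements of $\lie{ls}$, then $c(f)$ extended by zero is a coboundary on $Y$, because those elements vanish on vertex shuffles. The lemma follows.
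\end{proof}

\subsection{Step 3: Restriction to rank three}
Let $H=\Z^3$, and adjoin a new basis vector $e$ to $H\otimes\Q$. For $N\ge1$ and $a\in H/NH$, put $L_a=H+\Z(e+a/N)$.

Let $\varepsilon$ be the operation of expanding in decreasing powers of $e$ and taking the coefficient of $e^k$. Define it to be zero on the summands of $V^{++}$ with $\ell\not\subset H$, and on those of $V^\circ$ with $\Pi\not\subset H$. It maps the degree $k$ part of \eqref{four} for $L_a$ to the degree $0$ part of \eqref{four} for $H$. For an equivariant cochain $x$ in rank $4$, put
$$(R_Nx)(\Phi)=\sum_{a\in H/NH}\varepsilon\bigl(x_{L_a}[e,\Phi]\bigr),\qquad\Phi\in\Sh(H).$$
This cochain is $\GL(H)$-equivariant. Up to signs independent of $N$, the operator $R_N$ commutes with coboundaries and with $\partial$.

In $R_N(\bar\theta*f)$, only the planes $\Pi\subset H$ contribute. If $w$ generates $H/\Pi$, then $L_a/\Pi$ is one of the lattices $\Lambda_b=\Z w+\Z(e+bw/N)$, and each $b\bmod N$ occurs $N^2$ times. Regard $f$ as an element of $E^0(2,V_{k+2})$, and put
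$$\gamma_N=N^2\sum_{b\bmod N}\bigl(\text{coefficient of $e^kw^2$ in }f_{\Lambda_b}[e,w]\bigr).$$
Then $R_N(\bar\theta*f)=\pm\gamma_N\,\bar\theta*\bs_3$, and so
\begin{equation}\label{R1}
R_N\bigl(\partial(\bar\theta*f)\bigr)=\pm\gamma_Nz.
\end{equation}

In $R_N(\bs_{k+1}*z)$, only the line through $e$ contributes. In $L_a$ this line is generated by $\mathrm{ord}(a)e$, and the quotient by it is a lattice commensurable with $H$. By \eqref{Hc}, $z$ is a class of top degree on $X_3$, so it is determined by its integral. The group $\GL_3(\Q)$ preserves the volume and the orientation of the symmetric space. Hence the classes $z$ attached to commensurable lattices agree on a common subgroup of finite index. It follows that
\begin{equation}\label{R2}
R_N(\bs_{k+1}*z)=\eta_Nz,\qquad\eta_N=\sum_{a\in H/NH}\mathrm{ord}(a)^k.
\end{equation}

\subsection{Step 4: Hecke operators}
Let $\nu(f)$ be the coefficient of $x^ky^2$ in $f$, so that $\gamma_1=\nu(f)$. Assume $c(f)\in\{\lie{ls},\lie{ls}\}$. Lemma \ref{class}, \eqref{R1} and \eqref{R2} give
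\begin{equation}\label{prop}
\gamma_N=\nu(f)\,\eta_N\qquad\text{for all }N.
\end{equation}

The Hecke operator $T_N$ acts on $E^0(2,V_{k+2})$ by $(T_Nf)_\Lambda=N^{k+2}\sum f_{\Lambda'}$, where $\Lambda'$ runs over the lattices containing $\Lambda$ with index $N$. For $\Lambda=\Z Ne+\Z w$, these are the lattices $\Z w'+\Z(e'+bw'/d)$ with $dd'=N$, $e'=d'e$, $w'=w/d'$ and $b\bmod d$. Comparing the coefficients of $e^kw^2$ gives
$$\nu(T_Nf)=\sum_{dd'=N}d'^{\,k}\gamma_d.$$
Moreover $\sum\eta_NN^{-s}=\zeta(s)\zeta(s-k-3)/\zeta(s-k)$. So \eqref{prop} implies
\begin{equation}\label{eis}
\nu(T_Nf)=\nu(f)\sum_{d|N}d^{\,n-1}\qquad\text{for all }N.
\end{equation}

By the theory of Eichler, Shimura and Manin \cite{M,KZ}, the space $E^0(2,V_{n-2})\otimes\mathbb C$ has a basis of Hecke eigenvectors. It consists of $x^{n-2}-y^{n-2}$, on which $\nu$ vanishes, and the even period polynomials $r_g$ of the normalized cuspidal eigenforms $g$ of weight $n$. The polynomial $r_g$ has the same eigenvalues as $g$, and $\nu(r_g)$ is a non-zero multiple of $L(g,n-3)$. This value is non-zero, because the Euler product converges absolutely at $n-3$.

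Write $f=c_0(x^{n-2}-y^{n-2})+\sum c_gr_g$. By \eqref{eis}, the cusp form $\sum c_g\nu(r_g)g$ has the non-constant Fourier coefficients of a multiple of the Eisenstein series. It is therefore zero, and so all $c_g=0$. Then $f(x,0)=0$ gives $f=0$. This proves Proposition \ref{nonzero}. \qed

\vspace{.2cm}
\noindent{\bf Proof of Theorem \ref{exc}.}
Both sides vanish for odd $n$. They also vanish for $n=4,6$, where there are no non-zero push-invariant Lie polynomials of depth $4$ (see also the table in \cite{NW}). For even $n\ge8$ the target is $H_1(\lie k)_{4,n-4}$, which has dimension at most $s_n$ by Proposition \ref{hom}. The map is injective by Proposition \ref{nonzero}, so it is bijective. \qed

\section{The structure of $gr\,\gm$ (Theorem \ref{main})}\label{s6}

\noindent{\bf Proof of Theorem \ref{main}.}

\vspace{.1cm}
\noindent{\bf Step 1.} \emph{The homology of $\lie k_+$.}
By Proposition \ref{hom} and Theorem \ref{exc}, $H_1(\lie k_+)$ in depths $\le4$ is the direct sum of the $\Q\bs_n$ and $c(\sP)$. These generators have $k\ge2r$. So in the ranges
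$$q=2,\ r\le5\qquad\text{and}\qquad q=3,\ r\le6,$$
the space $\Lambda^q\lie k_+$ lives in degrees $k\ge2r\ge\binom{r-1}2$, where Proposition \ref{hom} applies. In these ranges we have
$$H_q(\lie k)=H_q(\lie k_+)\oplus\bs_1\wedge H_{q-1}(\lie k_+).$$
The second summand has dimension $s_{k+2}$ for $(q,r)=(3,3)$, and $s_{k+4}$ for $(q,r)=(2,5)$. It therefore exhausts the bounds of Proposition \ref{hom}. We conclude that
\begin{equation}\label{H23}
H_2(\lie k_+)=\sP\ \text{ in depths}\le5,\qquad H_3(\lie k_+)=0\ \text{ in depths}\le6.
\end{equation}

\vspace{.1cm}
\noindent{\bf Step 2.} \emph{The Lie algebra $\lie{bk}$.}
Since $\lie k_+=\lie{ls}$ in depths $\le4$, the composite $\lie{bk}\to gr\,\gm\subset\lie{ls}$ factors through $\lie k_+$. The generators of $\lie{bk}$ go to a minimal set of generators of $\lie k_+$ in depths $\le4$. By \eqref{H23}, its relations are all the relations of $\lie k_+$ in depths $\le5$. So $\lie{bk}\to\lie k_+$ is bijective in depths $\le4$ and injective in depth $5$. As $\lie k_+\subset\lie{ls}$ in these depths, $\iota$ is injective in depths $\le5$.

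In depths $\le6$, the Lie algebras $\lie{bk}$ and $\lie k_+$ have the same $\Lambda^3$ and $\Lambda^4$, and $\Lambda^2\lie{bk}$ injects into $\Lambda^2\lie k_+$. Thus $H_3(\lie{bk})=0$ in these depths. The minimal resolution of $\Q$ over $U\lie{bk}$ then has length $2$ in these depths, and its Euler characteristic gives (ii).

\vspace{.1cm}
\noindent{\bf Step 3.} \emph{Surjectivity.}
Give each $\sigma_n$ the value $1$ and each $\hat c(f)$ the value $4$. Let $F^r\subset\gm$ be spanned by the Lie monomials in these elements of total value $\ge r$. If $D$ denotes the depth filtration, then $F^r\subset D^r$ and $F^1=D^1=\gm$. The map $\iota$ factors as
$$\lie{bk}\twoheadrightarrow gr_F\,\gm\to gr_D\,\gm.$$
By Step 2, the second arrow is injective in depths $\le5$. By induction on $r$, this gives $F^r=D^r$ for $r\le6$. Hence $\iota$ is surjective in depths $\le6$. \qed

\vspace{.3cm}
\noindent{\bf Proof of Corollary \ref{five}.}
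By Step 2, $\lie{bk}\to\lie{ls}$ is surjective in depth $4$, so $gr^4\gm=\lie{ls}^4$. In view of \eqref{chain}, it remains to see that $\lie{lkrv}^4_n\subset\lie{ls}^4_n$ for even $n$.

An element of $\lie{lkrv}^4_n$ has even degree, so it is a function on $\cP$. By circ-neutrality, it vanishes on the shuffles of one vertex with three. Reversing a pentagon changes its sign in $\cP$. So the pentagons on five given vertices span a quotient of the representation of $S_5$ induced from the non-trivial character of the dihedral group of order $10$. This induced representation is twice the irreducible representation of dimension $6$. The vertex shuffles span a subrepresentation of dimension $12-3!=6$, which is therefore generated by any one non-zero shuffle. Hence our element vanishes on all of them. \qed

\begin{rem}
To obtain equality in depth $6$ by this method, one would need in particular the surjectivity of $\cD\to\cK$ in rank $6$. Step 2 of Proposition \ref{gen} would then require a description of the relations between polygons in rank $5$, which we do not have. For the same reason, we do not prove that $gr\,\lie{ds}=\lie{ls}$ in depth $5$.
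\end{rem}

\appendix
\section{Proof of Lemma \ref{pres}}\label{app}

Let $G(L)\subset\Sh(L)$ be spanned by the symbols made of chords of a single polygon. We view such a symbol as a connected graph on the vertices of the polygon. For $r\le3$, $G(L)$ is the Voronoi complex, and for $r=4$ it agrees with the Voronoi complex in degrees $\le4$ \cite{LS}. The Voronoi complex is a resolution of $\St(L)$ \cite{AGM}, so $G(L)$ is exact in degrees $1,2,3$.

We identify $\Lambda\cP$ with its image under \eqref{tree}. Lemma \ref{one} has the following consequence:

\vspace{.1cm}
\noindent$(*)$ \emph{In rank $\geq2$, a combination of polygons on one set of vertices whose cobracket vanishes in $\Lambda^2\cD$ is a combination of vertex shuffles.}
\vspace{.1cm}

\noindent{\bf Proof of (i).}
The six faces of a tetrahedron are the triangulations of the three quadrilaterals on its vertices. Since $d^2=0$, the two triangulations of a quadrilateral $\pi$ occur through $\pm[\pi]$. Now $(*)$ applies. \qed

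\vspace{.2cm}
\noindent{\bf Proof of (ii).}
Rank $1$ is clear. Let $r\ge2$, and let $\xi\in\cP(L)$ map to zero in $\cK(L)$. By induction, $\delta\xi=0$ in $\Lambda^2\cD$. We have $\cP=\cD$ in ranks $\le2$, so for $r\le3$ the element $\xi$ is a cycle of $G(L)$. For $r=2$ it is therefore zero. For $r=3$ it is the boundary of a combination of tetrahedra, and (i) applies.

Let $r=4$. By (i), adding products of a line and a tetrahedron to $\xi$ makes it a cycle, and hence a boundary $dw$. Let $\equiv$ denote equality modulo graphs that are not $2$-connected. Then $\xi\equiv dw$.

There are three $2$-connected graphs with five vertices and seven edges: the triangulated pentagon, the graph $K_{1,1,3}$, and the graph $K_4'$ obtained by subdividing an edge of $K_4$. There are two graphs with eight edges: the wheel, and the graph $K_4^+$ obtained by gluing a triangle to an edge of $K_4$. A symbol of type $K_4^+$ has exactly one face of type $K_4'$. This face determines it: the missing line is the intersection of the span of the two halves of the subdivided edge with the span of the five other lines.

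Let $\omega$ be a wheel on a vertex set $Z$. Add graphs of type $K_4^+$ on $Z$ to obtain a chain $\omega'$ whose boundary contains no $K_4'$. The graph $K_{2,3}$ is a face of exactly one $K_{1,1,3}$ on $Z$, and of no triangulated pentagon. Since $d^2=0$, the boundary $d\omega'$ contains no $K_{1,1,3}$ either. For the same reason, the five triangulations of each pentagon $\pi$ occur through a multiple of $[\pi]$.

Thus $d\omega'$ is a combination $\zeta$ of pentagons on $Z$, plus graphs with seven edges that are not $2$-connected. The latter are products of a line and a tetrahedron. By (i), $\delta\zeta=0$ in $\Lambda^2\cD$, and by $(*)$, $\zeta$ is a combination of vertex shuffles.

After changing $\xi$ by vertex shuffles, we may therefore assume that $w$ contains only graphs of type $K_4^+$. Since $\xi$ contains no $K_4'$, this forces $w=0$, and hence $\xi=0$. \qed

\begin{thebibliography}{FKRS}
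\bibitem[AT]{AT} A. Alekseev, C. Torossian, {\it The Kashiwara-Vergne conjecture and Drinfeld's associators}, Ann. of Math. {\bf 175} (2012), 415--463.
\bibitem[AGM]{AGM} A. Ash, P. Gunnells, M. McConnell, {\it Resolutions of the Steinberg module for $GL(n)$}, J. Algebra {\bf 349} (2012), 380--390.
\bibitem[AMP]{AMP} A. Ash, J. Miller, P. Patzt, {\it Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n(\Z)$ and $GL_n(\Z)$}, {\tt arXiv:2404.13776}.
\bibitem[B]{B} S. Baumard, {\it Aspects modulaires et elliptiques des relations entre multiz\^etas}, Ph.D. thesis, 2014.
\bibitem[BC]{BC} A. Borel, W. Casselman, {\it $L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. {\bf 50} (1983), 625--647.
\bibitem[BS]{BS} A. Borel, J.-P. Serre, {\it Corners and arithmetic groups}, Comment. Math. Helv. {\bf 48} (1973), 436--491.
\bibitem[BK]{BK} D. Broadhurst, D. Kreimer, {\it Association of multiple zeta values with positive knots via Feynman diagrams up to 9 loops}, Phys. Lett. B {\bf 393} (1997), 403--412.
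\bibitem[Br1]{Br1} F. Brown, {\it Mixed Tate motives over $\Z$}, Ann. of Math. {\bf 175} (2012), 949--976.
\bibitem[Br2]{Br2} F. Brown, {\it Depth-graded motivic multiple zeta values}, Compositio Math. {\bf 157} (2021), 529--572.
\bibitem[Br3]{Br3} F. Brown, {\it Zeta elements in depth 3 and the fundamental Lie algebra of a punctured elliptic curve}, {\tt arXiv:1504.04737}.
\bibitem[CRR]{CRR} S. Charlton, D. Radchenko, D. Rudenko, {\it Multiple polylogarithms and the Steinberg module}, {\tt arXiv:2505.02202}.
\bibitem[CP]{CP} T. Church, A. Putman, {\it The codimension-one cohomology of $SL_n\Z$}, Geom. Topol. {\bf 21} (2017), 999--1032.
\bibitem[D]{D} T. Deng, {\it Vanishing near the virtual cohomological dimension of $SL_n(\Z)$}, {\tt arXiv:2610.39960}.
\bibitem[Ec]{Ec} J. \'Ecalle, {\it The flexion structure and dimorphy: flexion units, singulators, generators, and the enumeration of multizeta irreducibles}, CRM Series {\bf 12} (2011), 27--211.
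\bibitem[F]{F} H. Furusho, {\it Double shuffle relation for associators}, Ann. of Math. {\bf 174} (2011), 341--360.
\bibitem[FKRS]{FKRS} H. Furusho, N. Komiyama, E. Raphael, L. Schneps, {\it On linearised and elliptic versions of the Kashiwara-Vergne Lie algebra}, {\tt arXiv:1706.08299}, version of January 2026.
\bibitem[G1]{G1} A. Goncharov, {\it Multiple polylogarithms, cyclotomy and modular complexes}, Math. Res. Lett. {\bf 5} (1998), 497--516.
\bibitem[G2]{G2} A. Goncharov, {\it The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}(\mathbb P^1-(\{0,\infty\}\cup\mu_N))$}, Duke Math. J. {\bf 110} (2001), 397--487.
\bibitem[G3]{G3} A. Goncharov, {\it Motivic fundamental group of $\mathbb G_m-\mu_N$ and modular manifolds}, {\tt arXiv:1910.10321}.
\bibitem[GHM]{GHM} M. Goresky, G. Harder, R. MacPherson, {\it Weighted cohomology}, Invent. Math. {\bf 116} (1994), 139--213.
\bibitem[H]{H} I. Horozov, {\it Cohomology of $GL(4,\Z)$ with non-trivial coefficients}, {\tt arXiv:math/0611847}; see also {\tt arXiv:2609.28869}.
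\bibitem[KZ]{KZ} W. Kohnen, D. Zagier, {\it Modular forms with rational periods}, in {\it Modular forms (Durham, 1983)}, Horwood, 1984, 197--249.
\bibitem[KRS]{KRS} A. Kupers, D. Rudenko, I. Sierra, {\it The Goncharov Lie coalgebra of a field}, {\tt arXiv:2606.23863}.
\bibitem[LS]{LS} R. Lee, R. Szczarba, {\it On the torsion in $K_4(\Z)$ and $K_5(\Z)$}, Duke Math. J. {\bf 45} (1978), 101--129.
\bibitem[M]{M} Yu. Manin, {\it Periods of parabolic forms and $p$-adic Hecke series}, Math. USSR Sb. {\bf 21} (1973), 371--393.
\bibitem[MPW]{MPW} J. Miller, P. Patzt, J. Wilson, {\it On rank filtrations of algebraic $K$-theory and Steinberg modules}, {\tt arXiv:2303.00245}.
\bibitem[NW]{NW} F. Naef, T. Willwacher, {\it Numerical computation of linearized KV and the Deligne-Drinfeld and Broadhurst-Kreimer conjectures}, {\tt arXiv:2508.08081}.
\bibitem[N]{N} A. Nair, {\it Weighted cohomology of arithmetic groups}, Ann. of Math. {\bf 150} (1999), 1--31.
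\bibitem[OAI]{OAI} OpenAI, {\it The Deligne-Drinfeld conjecture}, preprint, 2026, {\tt github.com/openai/math}.
\bibitem[OT]{OT} P. Orlik, H. Terao, {\it Arrangements of hyperplanes}, Springer, 1992.
\bibitem[S1]{S1} L. Schneps, {\it On the Poisson bracket on the free Lie algebra in two generators}, J. Lie Theory {\bf 16} (2006), 19--37.
\bibitem[S2]{S2} L. Schneps, {\it ARI, GARI, Zig and Zag: An introduction to Ecalle's theory of multiple zeta values}, {\tt arXiv:1507.01534}.
\bibitem[T]{T} K. Tasaka, {\it On linear relations among totally odd multiple zeta values related to period polynomials}, {\tt arXiv:1402.3391}.
\bibitem[W]{W} T. Willwacher, {\it The Deligne-Drinfeld conjecture after OpenAI}, {\tt arXiv:2610.15592}.
\end{thebibliography}

\end{document}
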